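# The kernel of the GKLO homomorphism: generators and relations for quantized Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kernel of the GKLO homomorphism, from a shifted Yangian or a shifted quantum affine algebra to difference operators, is generated by its Cartan part. This proves, in all finite types, the presentation of truncated shifted Yangians conjectured by Kamnitzer, Webster, Weekes and Yacobi, although the reducedness conjecture from which it was expected to follow is false. It also proves the conjecture of Finkelberg and Tsymbaliuk presenting quantized $K$-theoretic Coulomb branches by generators and relations. The same result holds for Yangians of simple quivers, and for quantum toroidal and quantum quiver algebras with generic parameters.

## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra with Cartan matrix $(c_{ij})_{i,j\in I}$ and symmetrizers $d_i$. Let $\lambda$ be a dominant coweight and let $\mu=\lambda-\sum m_i\alpha_i^\vee$ with $m_i\in\mathbb N$. The GKLO homomorphism $\Phi$ [GKLO, KWWY, BFN, FT1, NW] maps the shifted Yangian $Y_\mu$ (at $\hbar=1$), or the shifted quantum affine algebra $U_\mu$, to difference operators in variables $w_{i,r}$, $1\le r\le m_i$. The Cartan subalgebra contains the coefficients of series
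$$A_i(u)=u^{m_i}\Big(1+\sum_{r\ge1}A_i^{(r)}u^{-r}\Big)\qquad\text{with}\qquad \Phi(A_i(u))=\prod_{r=1}^{m_i}(u-w_{i,r}).$$

In simply-laced type, the image of $\Phi$ is the quantized Coulomb branch of a quiver gauge theory. So a description of $\ker\Phi$ is a presentation of the Coulomb branch. Two conjectures predict such a description.

1. For $Y_\mu$, the kernel is generated by the $A_i^{(r)}$ with $r>m_i$ ([KWWY], [BFN, Remark B.21]).
2. The quotient of the adjoint version of $U_\mu$ by analogous truncation relations is the quantized $K$-theoretic Coulomb branch over $\mathbb C(q)$ ([FT1, §8]). Shifted quantum affine algebras were introduced in [FT1] for this purpose.

### Previous results

The image of $\Phi$ is well understood. For surjectivity onto the Coulomb branch, see [BFN, We, NW] in homology and [FT2, VV, DK, JN] in $K$-theory. Tsymbaliuk [Ts], extending [FT2, FrT], expressed $\Phi$ on the positive and negative halves by evaluating shuffle elements. For the Borel half, Muthiah and Weekes [MW] showed that the kernel of the map from their limit algebra to a quantized zastava is generated by monopole operators.

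Less is known about the kernel on the whole algebra. The first conjecture was proved in type $A$ [KMWY, KPW], by way of the reducedness conjecture for affine Grassmannian slices. Besson, Hong and Yu [BHY] have since disproved reducedness in types $B_n$ $(n\ge3)$, $D_n$ $(n\ge 4)$, $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$. A version of the second conjecture was proved in [FT2] for $\mathfrak g=\mathfrak{sl}_n$, $\mu=0$, $\lambda=n\omega_{n-1}$. To my knowledge both conjectures were open in general.

### New results

In Theorems A and B, the coweights $\lambda,\mu$ are arbitrary, and the flavour parameters may be formal or take any values.

**Theorem A.** *Let $\mathfrak g$ be a simple Lie algebra, or the Kac–Moody algebra of a quiver without loops or multiple edges. The kernel of $\Phi$ on $Y_\mu$ is the two-sided ideal generated by the $A_i^{(r)}$ with $r>m_i$.*

By [We, Theorem A], this presents the quantized Coulomb branch of every such quiver at $\hbar=1$.

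**Theorem B.** *Let $\mathfrak g$ be simple, and let $q$ be an indeterminate or a nonzero complex number that is not a root of unity. For both the simply-connected and the adjoint version of $U_\mu$, the kernel of $\Phi$ is generated by its intersection with the Cartan subalgebra. For the adjoint version, this is the truncation ideal of [FT1], recalled in §7.2. In particular, the second conjecture holds in all $ADE$ types.*

**Theorem C.** *For the shifted quantum toroidal algebras of $\mathfrak{gl}_1$ and $\mathfrak{sl}_n$ and the shifted quantum quiver algebras of [Ts, §§3–5], with algebraically independent deformation parameters, the kernel of the GKLO-type homomorphism is generated by its intersection with the Cartan subalgebra.*

These follow from a single rigidity statement, Theorem 2.5, together with the next result.

**Theorem D.** *Let $(c_{ij})$ be a symmetrizable generalized Cartan matrix with $c_{ij}c_{ji}\le3$ for $i\neq j$. The positive half of its Yangian, or of its quantum loop algebra with $q$ not a root of unity, defined by Drinfeld's quadratic and Serre relations, embeds in the shuffle algebra.*

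Earlier cases include [NT, N2, N4, YZ]. For Yangians of general simple quivers, compare the injectivity question in [MW, §1.2].

We claim nothing at $\hbar=0$ or at roots of unity. On an integral form, our theorems identify the kernel as the intersection with the truncation ideal, but they do not give generators for this intersection. In particular, there is no conflict with [BHY].

### Method

We avoid the classical limit and filter instead by the number of raising and lowering operators. The two halves then commute, and the problem becomes an equality of two ideals in a commutative Noetherian ring. We check this equality after completion at each point.

The evaluation maps are those of [Ts]. Filtering by specializations on strings goes back to the work of Feigin and Odesskii; see [FHHSY, N3]. Completing at points and ordering strings by their starting positions was suggested by the diagrammatic description of Coulomb branches in [KTWWY].

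## 2. The rigidity theorem

Let $K$ be a field of characteristic $0$. Let $G$ be $\mathbb G_a$ or $\mathbb G_m$, with coordinate ring $\mathcal O=K[x]$ or $K[x^{\pm1}]$. A *translation* $\theta\in G(K)$ acts by $\theta x=x+\theta$ or $\theta x=\theta\cdot x$. In both cases we write composition of translations multiplicatively. Note that $\theta x-\theta y$ is a nonzero constant multiple of $x-y$.

Let $Q,Q'$ be polynomials in $u$ over a commutative ring, with $Q$ monic. We write $\langle Q\mid Q'\rangle$ for the ideal generated by the coefficients of the negative powers of $u$ in the expansion of $Q'/Q$ at $\infty$. It depends only on the ratio and is compatible with ring homomorphisms. It is the smallest ideal modulo which $Q$ divides $Q'$. If $Q'$ is monic and $\deg Q'<\deg Q$, it is the unit ideal.

**Definition 2.1.** A *datum* consists of:

- a finite set $I$ of colours, with a translation $\tau_i$ for each $i\in I$;
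- a finite set of arrows $h:i\to j$, with a fixed-point-free involution $h\mapsto\bar h$ that reverses direction;
- for each $h:i\to j$, a translation $t_h$ and an integer $b_h\ge1$ with $t_ht_{\bar h}=\tau_j^{b_h}$;
- kernels
$$\zeta_{ij}(x,y)=(\text{a unit of }\mathcal O\otimes\mathcal O)\cdot\Big(\frac{x-\tau_iy}{x-y}\Big)^{\delta_{ij}}\prod_{h:i\to j}(y-t_hx).$$

For $h:i\to j$ put $\sigma_h=\tau_j^{1-b_h}t_h$. A *site* is a pair $(i,a)\in I\times G(K)$. The datum is *admissible* if the graph on sites with edges $(i,a)\to(i,\tau_ia)$ and $(i,a)\to(j,\sigma_ha)$ has no oriented cycle.

Admissibility is unaffected by extending $K$. It generalizes the assumption on parameters in [N3]. Fix an admissible datum and a total order on sites such that
$$(i,\tau_ia)\prec(i,a),\qquad (j,\sigma_ha)\prec(i,a)\quad\text{for } h:i\to j. \tag{1}$$

**Lemma 2.2.** *(a) Each $\tau_i$ has infinite order, and $t_h\notin\tau_i^{\mathbb Z}$ for every loop $h$ at $i$.*

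*(b) Suppose $h:i\to j$ and $(i,a)\preceq(j,a')$. If $t_h\tau_i^ra=\tau_j^pa'$ with $r\ge0$, then $p\ge b_h$.*

*Proof.* (a) The first claim is clear. Suppose $t_h\in\tau_i^{\mathbb Z}$. Then $\sigma_h=\tau_i^n$ and $\sigma_{\bar h}=\tau_i^{n'}$ with $n+n'=2-b_h\le1$. So one of $n,n'$ is at most $0$, and this gives a cycle.

(b) We have $a'=\tau_j^{b_h-1-p}\sigma_h\tau_i^ra$. If $p<b_h$, then (1) gives $(j,a')\prec(i,a)$. ∎

### The shuffle algebra

For $k\in\mathbb N^I$, let $\Lambda_k=\bigotimes_i(\mathcal O^{\otimes k_i})^{\mathfrak S_{k_i}}$. The shuffle product on $\bigoplus_k\Lambda_k$ is
$$F*F'=\sum F(\mathbf x')F'(\mathbf x'')\prod_{x\in\mathbf x',\,y\in\mathbf x''}\zeta(x,y).$$
The sum is over all splittings of the variables, and the indices of $\zeta$ are the colours of its arguments.

Let $S$ be the subalgebra generated by the one-variable components. Then $S_k$ is spanned by the symmetrizations of
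$$g(x_1,\dots,x_n)\prod_{\alpha<\beta}\zeta(x_\alpha,x_\beta),\qquad g\in\mathcal O^{\otimes n}, \tag{2}$$
for all orderings of the colours. In particular, $S_k$ is an ideal of $\Lambda_k$. Multiplying the kernels by nonzero rational functions satisfying $f_{ij}(x,y)=f_{ji}(y,x)$ does not change the algebra $S$.

The *opposite datum* has translations $\tau_i^{-1}$, arrow parameters $\tau_j\tau_i^{-1}t_{\bar h}^{-1}$, the same $b_h$, and kernels $\zeta_{ji}(\tau_j^{-1}y,\tau_i^{-1}x)$. It replaces $\sigma_h$ by $\sigma_{\bar h}^{-1}$. This reverses the graph on sites, so the opposite datum is admissible. Its algebra $S^-$ is identified with the opposite algebra of $S^+:=S$ by sending $g(x)\in S^+$, of colour $i$, to $g(\tau_i^{-1}x)$.

The *double datum* is the disjoint union of the datum and its opposite. Its colours are $(i,\pm)$, and its kernels between opposite signs are $1$. It is admissible, and its algebra is $\widetilde S=S^+\otimes S^-$.

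**Example 2.3 (Cartan data).** Let $(c_{ij})$ be as in Theorem D. Let $\kappa$ be the translation $x\mapsto x-\frac12$ in the Yangian case and $x\mapsto q^{-1}x$ in the quantum case. Put $\tau_i=\kappa^{2d_i}$. For each $c_{ij}<0$, take one arrow $h:i\to j$ with $t_h=\kappa^{-d_ic_{ij}}$ and $b_h=-c_{ji}$. The usual kernels
$$\frac{x-y+d_ic_{ij}/2}{x-y},\qquad \frac{x-q^{-d_ic_{ij}}y}{x-y}$$
take the form required in Definition 2.1 after we multiply them, for $c_{ij}<0$, by $\pm(x-y)$ with a sign antisymmetric in $i,j$.

For such $i,j$ we have $-d_ic_{ij}=\max(d_i,d_j)$, so $\sigma_h=\kappa^{\min(d_i,d_j)+d_j-d_i}$. The total exponent of $\kappa$ along any closed walk of colours is therefore positive. Hence the datum is admissible.

**Example 2.4 (quiver data).** Take the double of any quiver, with all $\tau_i=\tau$ and all $b_h=1$. Then $\sigma_h=t_h$. The datum is admissible if no nonempty product of the elements $\tau$ and $t_h$, with repetitions allowed, equals $1$.

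### Statement

Fix $m\in\mathbb N^I$. Let $P$ be the tensor power of $\mathcal O$ with variables $w_{i,r}$, $1\le r\le m_i$. Let $\Gamma\subset P$ be the subring of functions symmetric in each colour, and put $A_i(u)=\prod_r(u-w_{i,r})\in\Gamma[u]$.

Let $L\supset P$ be a field with commuting $K$-automorphisms $T_{i,r}$, where $T_{i,r}$ sends $w_{i,r}$ to $\tau_iw_{i,r}$ and fixes the other $w_{j,s}$. Let $\mathcal D=\bigoplus_{\mathbf n}L\,T^{\mathbf n}$ be the skew group algebra, where $\mathbf n=(n_{i,r})$ runs over integer vectors. Finally, let $C$ be a ring with $\Gamma\subset C\subset L$ that has a $\Gamma$-basis which is linearly independent over $P$.

**Theorem 2.5.** *Let $B$ be a $K$-algebra generated by a subalgebra identified with $C$ and by elements $e_i^\pm[g]$, linear in $g\in\mathcal O$. Assume:*

**(B1)** *The maps $g\mapsto e_i^\pm[g]$ extend to algebra homomorphisms $S^\pm\to B$.*

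**(B2)** *We have $e_j^\pm[\mathcal O]\,C\subset C\,e_j^\pm[\mathcal O]$, and in $B((u^{-1}))$,*
$$e_j^\pm[g]\,A_i(u)=A_i(u)\,e_j^\pm\Big[g\cdot\Big(\frac{u-\tau_i^{\pm1}x}{u-x}\Big)^{\delta_{ij}}\Big].$$

**(B3)** *All commutators $[e_i^+[g],e_j^-[g']]$ lie in $C$.*

*Let $\Phi:B\to\mathcal D$ be a homomorphism that is the identity on $C$ and satisfies*
$$\Phi(e_i^\pm[g])=\sum_{r=1}^{m_i}g(w_{i,r})\,Y^\pm_{i,r}\,T_{i,r}^{\pm1}\qquad\text{for some }Y_{i,r}^\pm\in L^\times. \tag{3}$$
*Then $\Phi$ is injective.*

## 3. Local structure of the shuffle algebra

Proposition 4.1 and Theorem D can be checked after extending $K$. So in §§3, 4 and 6 we assume that $K$ is algebraically closed.

### Strings

A *shape* $\nu$ of degree $k$ is a finite collection of *strings* $s$. Each string has a colour and a length $\ell(s)\ge1$, and the lengths in colour $i$ add up to $k_i$. The *depth* of $\nu$ is $\|\nu\|=\sum_s\binom{\ell(s)}2$.

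The specialization $\mathrm{sp}_\nu$ substitutes for the variables of colour $i$ the values
$$y_s,\ \tau_iy_s,\ \dots,\ \tau_i^{\ell(s)-1}y_s\qquad(s\text{ of colour }i).$$
It maps $\Lambda_k$ to the ring $\Lambda_\nu$ of regular functions of the $y_s$ that are symmetric in strings of equal colour and length. The ring $\Lambda_\nu$ is finite over $\Lambda_k$. Put
$$S_k^{\le d}=\{F\in S_k:\ \mathrm{sp}_\nu F=0\text{ whenever }\|\nu\|>d\}.$$
This is a finite filtration of $S_k$, and $S_k^{\le-1}=0$.

Variables of one colour remain distinct under $\mathrm{sp}_\nu$, so a shuffle product can be specialized term by term. The factor $x-\tau_iy$ in $\zeta_{ii}$ gives the following rule.

> $(\star)$ A term of a shuffle product specializes to zero unless, along each string, the variables are assigned to the factors of the product in weakly increasing order.

### Completions

A closed point $z$ of $\operatorname{Spec}\Lambda_k$ is a multiset of sites. Write $\Lambda_z$ and $S_z$ for the completions at $z$. Their elements are symmetric power series in variables centred at the sites of $z$.

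The shuffle product $\Lambda_{k'}\otimes\Lambda_{k''}\to\Lambda_k$ is a map of finite $\Lambda_k$-modules. The completion of its source at $z$ is $\prod_{z'+z''=z}\Lambda_{z'}\widehat\otimes\Lambda_{z''}$. So we obtain products $\Lambda_{z'}\widehat\otimes\Lambda_{z''}\to\Lambda_z$, and likewise for $S$. They are given by the shuffle formula, restricted to the splittings in which the first factor receives the multiset $z'$. We use freely that completion and $\widehat\otimes$ are exact on finitely generated modules.

A *configuration* $\pi$ over $z$ is a shape $\nu$ together with a closed point of $\operatorname{Spec}\Lambda_\nu$ above $z$. Equivalently, it is a decomposition of $z$ into strings of sites $(i,a),(i,\tau_ia),\dots$. We call $(i,a)$ the *start* of such a string. Put $\|\pi\|=\|\nu\|$, and let $\mathrm{sp}_\pi:\Lambda_z\to\Lambda_\pi$ be the induced map of completed local rings.

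A *block* is a configuration whose strings all have the same start. A block is determined by its multiset of sites.

**Lemma 3.1.** *Let $z$ consist of the sites $(i,\tau_i^pa)$, $p\ge0$, with multiplicities $n_p$. Put $Q_p(u)=\prod(u-\tau_i^{-p}x)$, the product over the variables centred at $\tau_i^pa$.*

*(a) $S_z=\Lambda_z$.*

*(b) If $z$ is the multiset of a block $\beta$ with start $(i,a)$, then $\mathrm{sp}_\beta$ is surjective with kernel $\sum_{p\ge0}\langle Q_{p+1}\mid Q_p\rangle$.*

*Proof.* (a) Order the variables by increasing $p$. By Lemma 2.2(a), the product of kernels in (2) equals $\varphi/\Delta$. Here $\varphi$ is a unit, and $\Delta$ is the product over $p$ of the Vandermonde determinants of the variables centred at $\tau_i^pa$. The shuffle product in this order is
$$g\longmapsto\sum_{\omega\in\prod_p\mathfrak S_{n_p}}\omega(g\varphi/\Delta), \tag{4}$$
and this map is onto $\Lambda_z$.

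(b) The coefficients of the monic polynomials $Q_p$ are formal coordinates for $\Lambda_z$. The coefficients of $V_l(u)=\prod_{\ell(s)=l}(u-y_s)$ are formal coordinates for $\Lambda_\beta$. The map is $Q_p\mapsto\prod_{l>p}V_l$. Giving the $V_l$ is the same as giving the $Q_p$ subject to the conditions $Q_{p+1}\mid Q_p$. ∎

Let $\pi$ be a configuration over $z$. Group its strings into blocks $\beta_1,\dots,\beta_N$, with starts $v_1\prec\dots\prec v_N$ and multisets $z_1,\dots,z_N$. Put $M_\pi=\Lambda_{z_1}\widehat\otimes\cdots\widehat\otimes\Lambda_{z_N}$. Lemma 3.1 gives two maps
$$\mathrm{sh}_\pi:M_\pi\to S_z,\qquad r_\pi:M_\pi\twoheadrightarrow\Lambda_\pi .$$
The first is the shuffle product in this order. The second is the tensor product of the $\mathrm{sp}_{\beta_c}$.

Let $Z_\pi$ be the specialization of $\prod\zeta(x,y)$, the product over all pairs with $x$ in an earlier block than $y$. It is a nonzero rational function of the $y_s$.

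**Lemma 3.2.** *Let $\Theta\in M_\pi$, and let $\pi'$ be a configuration over $z$ with $\|\pi'\|\ge\|\pi\|$. Then*
$$\mathrm{sp}_{\pi'}\,\mathrm{sh}_\pi(\Theta)=\begin{cases}Z_\pi\,r_\pi(\Theta)&\text{if }\pi'=\pi,\\0&\text{otherwise.}\end{cases}$$
*In particular, $Z_\pi\in\Lambda_\pi$.*

*Proof.* Consider a nonzero term. It assigns the variables of $\pi'$ to the blocks, with block $c$ receiving the multiset $z_c$.

Take a variable in position $p\ge0$ of a string of $\pi'$ with start $v$, so that its site is $\tau^pv$, where $\tau$ is the translation of its colour. If it is assigned to block $c$, its site is also $\tau^{p'}v_c$ for some $p'\ge0$. By $(\star)$, the first variable of its string is assigned to a block $c_0\le c$. Hence $v\preceq v_{c_0}\preceq v_c$. By (1), this means $p\le p'$, with equality only if $v=v_c$.

Summed over all variables, the numbers $p$ give $\|\pi'\|$ and the numbers $p'$ give $\|\pi\|$. So equality holds throughout, and each string of $\pi'$ is assigned entirely to the block with the same start. A block is determined by its multiset, so $\pi'=\pi$. The unique surviving term is $Z_\pi r_\pi(\Theta)$. ∎

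**Lemma 3.3.** *If $F\in S_k^{\le d}$ and $\|\pi\|=d$, then $\mathrm{sp}_\pi F\in Z_\pi\Lambda_\pi$.*

*Proof.* The ring $\Lambda_\pi$ consists of the invariants of a finite group in the power series ring of the $y_s$. So it suffices to prove divisibility in that factorial ring.

Take two strings $s,s'$ with starts $(i,a)\prec(j,a')$ and lengths $l,l'$. Their contribution to $Z_\pi$ is a unit times a power of the prime $f=y_{s'}-\theta y_s$, where $\theta a=a'$. Different pairs of strings give different primes, so we may treat one pair at a time.

*Case 1: $i=j$ and $a=\tau_i^pa'$ for some $p$.* Then $p\ge1$. By Lemma 2.2(a), no arrow factor vanishes along $f=0$. The remaining factors telescope to
$$\prod_{\alpha=0}^{l-1}\frac{\tau_i^\alpha y_s-\tau_i^{l'}y_{s'}}{\tau_i^\alpha y_s-y_{s'}}.$$
This has order $1$ along $f=0$ if $p\le l'<p+l$, and order $0$ otherwise.

Suppose the order is $1$. On $f=0$, the two strings can be recut into strings of lengths $p+l$ and $l'-p$, the second possibly empty. Since $p+l>\max(l,l')$, the new shape has greater depth. So $\mathrm{sp}_\pi F$ vanishes on $f=0$.

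*Case 2: all other pairs.* The order of $Z_\pi$ along $f=0$ is the number of triples $(h,r,p)$ with
$$h:i\to j,\qquad 0\le r<l,\qquad 0\le p<l',\qquad t_h\tau_i^ra=\tau_j^pa'.$$
For such a triple, Lemma 2.2(b) gives $p\ge b_h$. So all three of
$$x=\tau_i^ry_s,\qquad y=\tau_j^py_{s'},\qquad y^-=\tau_j^{p-b_h}y_{s'}$$
occur among the specialized variables. Both $y-t_hx$ and $x-t_{\bar h}y^-$ are multiples of $f$.

Write $F$ as a sum of terms of the form (2). In a term with nonzero specialization, $y^-$ precedes $y$, by $(\star)$. So either $x$ precedes $y$, and the term contains the factor $y-t_hx$, or $y^-$ precedes $x$, and it contains the factor $x-t_{\bar h}y^-$. Different triples give different factors of (2). No denominator is divisible by $f$. Hence every term vanishes to the required order. ∎

## 4. The kernel of evaluation

We now apply §3 to the double datum. Say that an integer vector $\mathbf n=(n_{i,r})$ has *degree* $k$ if $k_{(i,\pm)}=\sum_r\max(\pm n_{i,r},0)$ for all $i$ and both signs. For such $\mathbf n$, define a $\Gamma$-algebra map
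$$\mathrm{ev}_{\mathbf n}:\Gamma\otimes\Lambda_k\to P$$
by substituting for the variables of colour $(i,\pm)$ the values $\tau_i^{\pm p}w_{i,r}$, for all $r$ and $0\le p<\pm n_{i,r}$.

Define an ideal of $\Gamma\otimes\Lambda_k$ by
$$\mathfrak a_k=\sum_{i\in I}\Big\langle\prod_x(u-x)\ \Big|\ A_i(u)\prod_x(u-\tau_i^{\pm1}x)\Big\rangle .$$
Here $x$ runs over the variables of both colours $(i,\pm)$, and the sign is that of $x$.

Regard $\Gamma\otimes\widetilde S$ as an algebra with $\Gamma$ central. Let $\mathcal N$ be its right ideal generated by all the spaces $\mathfrak a_k\cdot(\Gamma\otimes\widetilde S_k)$, where the dot denotes the ordinary product of functions. Each $\mathcal N_k$ is a $\Gamma\otimes\Lambda_k$-submodule.

**Proposition 4.1.** *$\mathcal N_k$ equals*
$$\mathcal E_k:=\{\xi\in\Gamma\otimes\widetilde S_k:\ \mathrm{ev}_{\mathbf n}\xi=0\text{ for all }\mathbf n\text{ of degree }k\}.$$

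*Proof.* Under $\mathrm{ev}_{\mathbf n}$, the $i$-th ratio in the definition of $\mathfrak a_k$ telescopes to the polynomial $\prod_r(u-\tau_i^{n_{i,r}}w_{i,r})$. So $\mathrm{ev}_{\mathbf n}(\mathfrak a_k)=0$. By $(\star)$, each nonzero term of $\mathrm{ev}_{\mathbf n}(F*F')$ contains a factor $\mathrm{ev}_{\mathbf n'}(F)$ for some $\mathbf n'$. Hence $\mathcal N_k\subset\mathcal E_k$.

Both sides are finitely generated modules over the Noetherian ring $\Gamma\otimes\Lambda_k$. So it suffices to prove equality after completing at a closed point $(\gamma,z)$. Denote this completion by a hat. Extend the maps of §3 linearly over the completed local ring $\Gamma_\gamma$.

Let $\xi\in\widehat{\mathcal E}_k$ be killed by all $\mathrm{sp}_\pi$ with $\|\pi\|>d$. We will subtract an element of $\widehat{\mathcal N}_k$ so that the same holds for $d-1$. Descending induction on $d$ then finishes the proof.

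Fix a configuration $\pi$ over $z$ of shape $\nu$ and depth $d$. Put $X_i(u)=\prod(u-y_s)$, the product over the strings of both colours $(i,\pm)$. Let
$$\mathfrak b=\sum_i\langle X_i\mid A_i\rangle\subset\Gamma\otimes\Lambda_\nu,$$
and let $\mathfrak b_\pi$ be its extension to $\Gamma_\gamma\widehat\otimes\Lambda_\pi$.

**Step 1: $\mathrm{sp}_\pi\xi=Z_\pi g_\pi$ for some $g_\pi\in\mathfrak b_\pi$.**

By exactness of completion, $\xi$ lies in the completion of $\Gamma\otimes\widetilde S_k^{\le d}$. So Lemma 3.3 gives $\mathrm{sp}_\pi\xi=Z_\pi g_\pi$ with $g_\pi\in\Gamma_\gamma\widehat\otimes\Lambda_\pi$. If $\deg X_i>m_i$ for some $i$, then $\mathfrak b$ is the unit ideal and we are done.

Otherwise, choose $\mathbf n$ whose nonzero entries in each colour are the signed lengths of the strings of $\nu$. Send each $y_s$ to the corresponding $w_{i,r}$. This identifies $(\Gamma\otimes\Lambda_\nu)/\mathfrak b$ with the ring $P^{\mathbf n}$ of invariants in $P$ of the stabilizer of $\mathbf n$. Indeed, both rings parametrize factorizations of the $A_i$ into monic factors of the same prescribed degrees.

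Under this identification, $\mathrm{sp}_\nu$ becomes $\mathrm{ev}_{\mathbf n}$. Therefore $Z_\pi g_\pi\in\mathfrak b_\pi$. The quotient by $\mathfrak b_\pi$ is either zero or a completed local ring of the smooth algebra $P^{\mathbf n}$. In the second case it is a domain, and $Z_\pi$ is nonzero in it because the $y_s$ become independent variables. Hence $g_\pi\in\mathfrak b_\pi$.

**Step 2: every $g\in\mathfrak b_\pi$ equals $r_\pi(\Theta)$ for some $\Theta$ with $\mathrm{sh}_\pi(\Theta)\in\widehat{\mathcal N}_k$.**

Factor $X_i=\prod_aX_{i,a}$ according to the point $a$ at which $y_s$ is centred. These factors are pairwise comaximal, so $\mathfrak b_\pi=\sum_{i,a}\langle X_{i,a}\mid A_i\rangle$. We may therefore assume that $g\in\langle X_{i,a}\mid A_i\rangle$.

Let $\mathcal T$ consist of the following blocks of $\pi$:

- those of sign $+$ with start $\preceq((i,+),a)$;
- those of sign $-$ with start $\preceq((i,-),a)$.

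Opposite signs commute in $\widetilde S$. So $\mathrm{sh}_\pi$ is unchanged if the blocks in $\mathcal T$ are multiplied first.

Let $k'$ be the total degree of $\mathcal T$. Let $\mathfrak a_{\mathcal T}\subset\Gamma_\gamma\widehat\otimes M_\pi$ be the ideal generated by $\mathfrak a_{k'}$, written in the variables of $\mathcal T$. Its generators are symmetric in those variables, so they can be pulled out of the shuffle product over $\mathcal T$. Thus $\mathrm{sh}_\pi(\mathfrak a_{\mathcal T})\subset\widehat{\mathcal N}_k$.

Since $r_\pi$ is surjective, $r_\pi(\mathfrak a_{\mathcal T})$ is an ideal. By telescoping, it contains $\langle X\mid A_iX'\rangle$, where
$$X=\prod_s(u-y_s),\qquad X'=\prod_s\big(u-\tau_i^{\pm\ell(s)}y_s\big),$$
and $s$ runs over the strings of colours $(i,\pm)$ in $\mathcal T$.

The polynomial $X_{i,a}$ divides $X$. No root of $X'$ is centred at $a$: otherwise, by (1), the corresponding string would start at a site $\succ((i,\pm),a)$ and would not be in $\mathcal T$. So $X'$ is invertible modulo $X_{i,a}$. It follows that $X_{i,a}$ divides $A_i$ modulo $r_\pi(\mathfrak a_{\mathcal T})$. Hence $g\in r_\pi(\mathfrak a_{\mathcal T})$.

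**Conclusion.** For each $\pi$ of depth $d$, choose $\Theta_\pi$ for $g_\pi$ as in Step 2. The element $\xi-\sum_\pi\mathrm{sh}_\pi(\Theta_\pi)$ lies in $\widehat{\mathcal E}_k$. By Lemma 3.2, it is killed by all specializations of depth at least $d$. ∎

## 5. Proof of Theorem 2.5

For a word $\mathbf i$ of length $N$ in the colours $(i,\pm)$ and $g\in\mathcal O^{\otimes N}$, define the product $e_{\mathbf i}[g]\in B$ by multilinearity. Let $B_N$ be the left $C$-span of such products of length at most $N$. By (B2), this is an exhaustive algebra filtration, with $B_{-1}=0$.

By (B1) and (B3), there is a homomorphism $\rho:\widetilde S\to\operatorname{gr}B$. Its left $C$-linear extension $\rho:C\otimes\widetilde S\to\operatorname{gr}B$ is surjective. Iterating (B2) gives
$$\rho(F)A_i(u)=A_i(u)\,\rho\Big(F\cdot\prod_x\frac{u-\tau_i^{\pm1}x}{u-x}\Big),$$
where $x$ runs over the variables of colours $(i,\pm)$. The left side contains no negative powers of $u$. So $\rho$ kills $\mathfrak a_k\cdot\widetilde S_k$, and hence kills $C\mathcal N$.

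Let $b\in B_N\cap\ker\Phi$. We show that $b\in B_{N-1}$, which proves the theorem by induction. Write the class of $b$ in $B_N/B_{N-1}$ as $\sum_{|k|=N}\rho(\xi_k)$, with $\xi_k\in C\otimes\widetilde S_k$.

Let $\mathbf n$ have degree $k$, where $|k|=N$. Consider the coefficient of $T^{\mathbf n}$ in $\Phi(\cdot)$. It vanishes on $B_{N-1}$, and on words of length $N$ whose degree is not $k$. So it defines a $C$-linear map $\phi:C\otimes\widetilde S_k\to L$ with $\phi(\xi_k)=0$.

By (3), the value of $\phi$ on the element corresponding to $e_{\mathbf i}[g]$ has the form
$$\sum_{\mathbf r}g(x_1,\dots,x_N)\,Y_{\mathbf r},\qquad Y_{\mathbf r}\in L^\times.$$
Here $\mathbf r=(r_1,\dots,r_N)$ runs over the choices of summands in (3) with total shift $\mathbf n$, and $x_\alpha$ is the image of $w_{i_\alpha,r_\alpha}$ under the preceding shifts.

No two shifts cancel, since $\sum|n_{i,r}|=N$. So the $x_\alpha$ are exactly the values used by $\mathrm{ev}_{\mathbf n}$, in some order. This gives
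$$\phi(fF)=\mathrm{ev}_{\mathbf n}(f)\,\phi(F)\qquad(f\in\Lambda_k,\ F\in\widetilde S_k).$$
Distinct $\mathbf r$ give distinct points $(x_1,\dots,x_N)$, and distinct characters of $\mathcal O^{\otimes N}$ are linearly independent over $L$. So $\phi(F)\ne0$ for some $F\in\widetilde S_k$. Applying the last formula to the ordinary product $\xi_kF$ in two ways, we obtain
$$\mathrm{ev}_{\mathbf n}(\xi_k)\,\phi(F)=\phi(\xi_kF)=\mathrm{ev}_{\mathbf n}(F)\,\phi(\xi_k)=0 .$$

Thus $\mathrm{ev}_{\mathbf n}(\xi_k)=0$ in $L$ for every $\mathbf n$ of degree $k$. Expand $\xi_k$ in the given $\Gamma$-basis of $C$. This basis is independent over $P$, so every coefficient lies in $\mathcal E_k$. By Proposition 4.1, $\xi_k\in C\mathcal N_k$. Hence $\rho(\xi_k)=0$ for all $k$, and $b\in B_{N-1}$. ∎

## 6. Proof of Theorem D

Use the datum of Example 2.3. The positive half $U^+$ is generated by elements $e_i[g]$, linear in $g\in\mathcal O$. We write its relations with a variable attached to each letter. The first family is
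$$e_i(x)e_j(y)\big[g\,(x-y)^{\delta_{ij}}\zeta_{ji}(y,x)\big]=e_j(y)e_i(x)\big[g\,(x-y)^{\delta_{ij}}\zeta_{ij}(x,y)\big]\tag{Q}$$
for all $g(x,y)$. For $c_{ij}=0$, this says that $e_i$ and $e_j$ commute. The second family is
$$\sum_{r=0}^{b+1}(-1)^r\binom{b+1}{r}\,e_i(x_0)\cdots e_i(x_{r-1})\,e_j(y)\,e_i(x_r)\cdots e_i(x_b)\,[g]=0\tag{S}$$
for $b=-c_{ij}\ge1$ and all $g$ symmetric in $x_0,\dots,x_b$. In the quantum case the binomials are $q^{d_i}$-binomials.

These relations hold in $S$. This is a standard fact about finite types of rank at most two; see [NT] and [FrT, Appendix B]. We must show that the resulting surjection $U^+\to S$ is injective.

Multiplication of $g$ by symmetric functions preserves the ideal of relations. So $U_k^+$ is a finitely generated $\Lambda_k$-module, and it suffices to treat its completions $U_z^+$.

The module $U_z^+$ is spanned by subspaces $[v_1\cdots v_n]$, one for each ordering of the multiset $z$. The subspace $[v_1\cdots v_n]$ consists of the products with an arbitrary power series $g$ centred at $(v_1,\dots,v_n)$. We call these subspaces *words*. The rules below may be applied to consecutive letters inside any word.

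Say that $v'$ *obstructs* $v=(j,a)$ if $v'=(j,\tau_j^{-1}a)$, or if $v'=(i,t_ha)$ for an arrow $h:j\to i$. If $v'$ does not obstruct $v$, the coefficient of $v'v$ in (Q) is a unit. This gives the first rule.

**(R1)** *If $v'$ does not obstruct $v$, then $[v'v]\subset[vv']$.*

**(R2)** *Let $h:j\to i$ and $b=b_h$. Let $v=(j,a)$, and put $v_p=(i,\tau_i^{p-b}t_ha)$ for $0\le p\le b$. Then $[v_0\cdots v_bv]$ lies in the span of the orderings of these sites that do not begin with $v_0$.*

To prove (R2), complete (S) at these sites. They are distinct, so $g$ becomes an arbitrary power series. Each ordering occurs once in the relation, and $v_0\cdots v_bv$ has coefficient $\pm1$.

Consider any other ordering that begins with $v_0$. Some letter other than $v_0$ then comes before its predecessor in the list $v_0,\dots,v_b,v$. Among these sites, that predecessor is the only one obstructing it. By (R1), the letter can be moved to the front. This proves (R2).

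**Lemma 6.1.** *For $z$ as in Lemma 3.1, the map $U_z^+\to\Lambda_z$ is an isomorphism. The words beginning with $(i,\tau_i^{p+1}a)$ span the ideal $\langle Q_{p+1}\mid Q_p\rangle$.*

*Proof.* By (R1), $U_z^+$ equals the word sorted by increasing $p$, and on this word the map is (4). An element $g$ is in the kernel of (4) exactly when the antisymmetrization of $g\varphi$ is zero. In characteristic $0$, such a $g\varphi$ is a sum of functions, each symmetric in two adjacent variables $x,y$ centred at the same site.

If $g\varphi$ is symmetric in $x,y$, then $g=f\cdot(x-y)\zeta_{ii}(y,x)$ with $f$ symmetric in $x,y$. Such an element is zero in $U_z^+$ by (Q). With Lemma 3.1(a), this proves the first claim.

For the second claim, let $x$ be centred at $v=(i,\tau_i^{p+1}a)$, and put $\bar x=\tau_i^{-p-1}x$. The product $\prod_{y\ne x}\zeta(x,y)$ is a unit times $Q_p(\bar x)/(\partial_uQ_{p+1})(\bar x)$. The ring $\Lambda_v\widehat\otimes\Lambda_{z-v}$ is spanned over $\Lambda_z$ by the powers of $\bar x$. So the words beginning with $v$ span the ideal generated by
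$$\sum_{x\text{ centred at }v}\frac{\bar x^{\,n}\,Q_p(\bar x)}{(\partial_uQ_{p+1})(\bar x)},\qquad n\ge0 .$$
These are the coefficients of $u^{-n-1}$ in $Q_p/Q_{p+1}$. ∎

Taking multiplicities $n_0=1$ and $n_1=2$, we obtain a third rule.

**(R3)** *If $v'=(i,a)$ and $v=(i,\tau_ia)$, then $[v'vv]$ lies in the span of words beginning with $v$.*

**Lemma 6.2.** *$U_z^+$ is spanned by the words that are concatenations of strings with weakly increasing starts.*

*Proof.* We use induction on the lexicographic order of words. Cut a word into maximal strings. If the word is not of the stated form, it contains a string $v_0\cdots v_l$ followed by a letter $v\prec v_0$ that does not continue the string.

All letters of $v_0\cdots v_lv$ except the first are $\prec v_0$. So it suffices to rewrite this subword in terms of orderings that begin with a different letter. At most one $v_p$ obstructs $v$, and there are three cases.

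- *No $v_p$ obstructs $v$.* Move $v$ to the front by (R1).
- *Some $v_p$ obstructs $v$ and has the same colour.* Then $p<l$ and $v=v_{p+1}$. Move $v$ next to $v_{p+1}$ and apply (R3). Then move the leading $v$ to the front by (R1).
- *Some $v_p$ obstructs $v$ through an arrow $h$.* Lemma 2.2(b) gives $p\ge b_h$. Move $v$ next to $v_p$ and apply (R2) to $v_{p-b_h}\cdots v_pv$. The new first letter of this piece is not obstructed by any $v_r$ with $r<p-b_h$. Move it to the front by (R1). ∎

We now prove that $U_z^+\to S_z$ is injective, by induction on $|z|$. Let $v$ be the largest site of $z$. Let $\mathcal F_n$ be the span of the words in which $v$ occurs only among the last $n$ letters. Then $\mathcal F_0=0$ and $\mathcal F_{|z|}=U_z^+$. Suppose that $\xi\in\mathcal F_n$ maps to zero, where $n\ge1$. It suffices to show that $\xi\in\mathcal F_{n-1}$.

Apply Lemma 6.2 to the last $n$ letters. Modulo $\mathcal F_{n-1}$, these letters begin with $v$. Since $v$ is the largest site, all their strings then start at $v$. Hence
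$$\xi\equiv\sum_\beta(\text{the product of }\Theta_\beta)\pmod{\mathcal F_{n-1}},\qquad \Theta_\beta\in U^+_{z-z_\beta}\widehat\otimes\,U^+_{z_\beta}.$$
Here $\beta$ runs over the blocks with start $v$ whose multiset $z_\beta\subset z$ has size $n$ and contains every copy of $v$. By induction and Lemma 6.1, the tensor product equals $S_{z-z_\beta}\widehat\otimes\Lambda_{z_\beta}$.

Fix $\beta$. Specialize at the configuration consisting of $\beta$ and strings of length one. By $(\star)$, in a nonzero term all $n$ variables of $\beta$ come at or after the first occurrence of $v$. So this specialization kills the image of $\mathcal F_{n-1}$, and it kills the summands with $\beta'\ne\beta$. It sends the summand for $\beta$ to $(1\otimes\mathrm{sp}_\beta)(\Theta_\beta)$ times a nonzero rational function.

Therefore $\Theta_\beta\in S_{z-z_\beta}\widehat\otimes\ker\mathrm{sp}_\beta$. By Lemmas 3.1(b) and 6.1, $\ker\mathrm{sp}_\beta$ is spanned by words that do not begin with $v$. So $\xi\in\mathcal F_{n-1}$. ∎

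## 7. Proofs of Theorems A, B and C

### 7.1 Shifted Yangians

Let $R$ be a commutative domain over $\mathbb C$ containing the flavour parameters, and extend the scalars of $Y_\mu$ to $R$. Let $p_i(u)\in R[u]$ be the monic polynomials that encode these parameters. The series $A_i(u)$ are determined by
$$H_i(u)=p_i(u)\,\frac{\prod_{j\ne i}\prod_{n=1}^{-c_{ji}}A_j\big(u-\frac12d_ic_{ij}-nd_j\big)}{A_i(u)A_i(u-d_i)}. \tag{5}$$
In finite type, these equations have a unique solution over any commutative $R$-algebra, because the Cartan matrix is invertible.

Use the additive datum of Example 2.3, so that $\tau_ix=x-d_i$. Put
$$e_i^+[x^{r-1}]=E_i^{(r)},\qquad e_i^-[(x+d_i)^{r-1}]=F_i^{(r)}.$$
The GKLO homomorphism ([BFN, Theorem B.15], [NW]) then has the form (3), with $L=\operatorname{Frac}(R\otimes P)$.

Let $B$ be the quotient of $Y_\mu$ by the $A_i^{(r)}$ with $r>m_i$. Its Cartan part is generated over $R$ by the remaining $A_i^{(r)}$, whose images under $\Phi$ are algebraically independent. So $\Phi$ identifies the Cartan part with $C=R\otimes\Gamma$. A $\mathbb C$-basis of $R$ is a $\Gamma$-basis of $C$ that is independent over $P$.

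Condition (B1) follows from Theorem D, since the relations among the $F$'s are opposite to those among the $E$'s. Condition (B3) is a defining relation.

For (B2), write the relation between $H$ and $E$ as
$$e_j^+[g]\,H_i(u)=H_i(u)\,e_j^+[g\chi_{ij}],\qquad \chi_{ij}=\frac{u-x-d_ic_{ij}/2}{u-x+d_ic_{ij}/2}.$$
Replacing $A_j(u)$ by $A_j(u)\frac{u-\tau_jx}{u-x}$ multiplies the right side of (5) by $\chi_{ij}$, because the product telescopes. Uniqueness of the solution of (5) now gives (B2) for $e^+$. For $e^-$, use the inverse ratios, evaluated at $\tau_j^{-1}x$.

In Kac–Moody type, as in [KTWWY, §4] and [We], the $A_i^{(r)}$ are among the generators, (5) defines $H_i(u)$, and (B2) is a defining relation. In all cases, Theorem 2.5 shows that $\Phi$ is injective on $B$. This proves Theorem A. ∎

### 7.2 Shifted quantum affine algebras

Let $K=\mathbb C(q)$ or $\mathbb C$. Let $R$ be a commutative domain over $K$ in which the flavour parameters are units. Let $U^0$ be the Cartan subalgebra of $U_\mu$ over $R$, and let $B$ be the quotient of $U_\mu$ by the ideal generated by $U^0\cap\ker\Phi$. The image of $U^0$ in $B$ is identified with $C=\Phi(U^0)$.

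Use the multiplicative datum of Example 2.3. Put $q_i=q^{d_i}$ and
$$e_i^+[x^r]=e_{i,r},\qquad e_i^-[(\tau_i^{-1}x)^r]=f_{i,r}.$$
The homomorphism of [FT1, Theorem 7.1], recalled in [Ts, §2], has the form (3), with $L=\operatorname{Frac}R[w_{i,r}^{\pm1/2}]$. It sends $\psi_i^+(u)/\psi_{i,0}^+$ to
$$\mathsf Z_i(u)\,\frac{\prod_{j\ne i}\prod_{n=1}^{-c_{ji}}W_j(q_j^{-c_{ji}-2n}u)}{W_i(u)\,W_i(q_i^{-2}u)},\qquad W_i(u)=u^{-m_i}A_i(u), \tag{6}$$
where $\mathsf Z_i(u)$ encodes the flavour parameters.

After taking logarithms, solving (6) for the $W_i$ amounts to inverting the matrices $(q^{nd_ic_{ij}}-q^{-nd_ic_{ij}})_{i,j}$ for $n\ge1$. In finite type these are invertible when $q$ is not a root of unity. So the coefficients of $A_i(u)$ lie in $C$. The same argument with $\psi^-$ gives the coefficients of $\prod_r(1-u/w_{i,r})$. Hence $\Gamma\subset C$.

The ring $C$ is spanned over $R\otimes\Gamma$ by a group of monomials in the elements $\prod_rw_{i,r}^{1/2}$. Take representatives of this group modulo the monomials with integral exponents, and multiply them by a $K$-basis of $R$. This gives a $\Gamma$-basis of $C$ that is independent over $P$.

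Conditions (B1)–(B3) follow as in §7.1, with (6) in place of (5) and with
$$\chi_{ij}=\frac{u-q^{d_ic_{ij}}x}{u-q^{-d_ic_{ij}}x}.$$
The inclusion in (B2) follows from the defining relations between $U^0$ and the $e$'s and $f$'s. Theorem 2.5 now gives the first assertion of Theorem B.

In the adjoint version, $U^0$ is generated over $R$ by the coefficients of series $A_i^\pm(u)=\sum_{r\ge0}A^\pm_{i,\pm r}u^{\mp r}$ and by the inverses of their constant terms. Here $\Phi(A_i^+(u))=W_i(u)\prod_rw_{i,r}^{-1/2}$. The truncation relations of [FT1, §8] hold under $\Phi$, and they amount to
$$A^\pm_{i,\pm r}=0\ \ (r>m_i),\qquad A_i^-(u)=(-u)^{m_i}A_i^+(u),\qquad A^+_{i,0}A^+_{i,m_i}=(-1)^{m_i}.$$
At a vertex with $m_i=0$, the last relation leaves a sign undetermined and must be read as $A^+_{i,0}=1$.

Modulo these relations, $U^0$ is generated by $(A^+_{i,0})^{\pm1},A^+_{i,1},\dots,A^+_{i,m_i-1}$, for the vertices with $m_i\ge1$. The images of these $A^+_{i,r}$ under $\Phi$ are algebraically independent over $R$. So the truncation relations generate $U^0\cap\ker\Phi$, and therefore generate $\ker\Phi$.

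In $ADE$ type, this proves that the truncated algebra injects into the quantized $K$-theoretic Coulomb branch over $\mathbb C(q)$. Surjectivity is known. The Coulomb branch is generated by its Cartan part and the dressed minuscule monopole operators [FT2, DK], and these lie in the image by [Ts, §2] and [NT]; see also [VV, JN]. This proves Theorem B. ∎

### 7.3 Toroidal and quiver algebras

In the notation of [Ts], the three families correspond to the following quiver data, up to symmetric factors in the kernels.

| Algebra | $\tau$ | $t_h,\ t_{\bar h}$ | Independent parameters |
|---|---|---|---|
| toroidal $\mathfrak{gl}_1$ | $q_1^{-1}$ | $q_2,\ q_3$ | $q_2,\ q_3$ |
| toroidal $\mathfrak{sl}_n$ | $q^{-2}$ | $q^{-1}d^{-1},\ q^{-1}d$ | $q,\ d$ |
| quiver | $q$ | $t_e,\ q/t_e$ | $q$ and the $t_e$ |

These data are admissible by Example 2.4. Condition (B1) holds because the positive half embeds in the shuffle algebra, by [N1], [N2] and [NSS] respectively, as recalled in [Ts].

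The homomorphisms have the form (3). In all three cases, (6) is replaced by
$$\mathsf Z_i(u)\,\frac{\prod_{h:i\to j}W_j(t_hu)}{W_i(u)\,W_i(\tau u)}.$$
The matrices to be inverted are now $\big(\delta_{ij}(1+\tau^{-n})-\sum_{h:i\to j}t_h^{-n}\big)_{i,j}$. They tend to the identity as $\tau$ and all $t_h$ tend to infinity. So they are invertible when the parameters are algebraically independent.

Replacing $A_j(u)$ by $A_j(u)\frac{u-\tau x}{u-x}$ multiplies the displayed expression by $\zeta_{ji}(x,u)/\zeta_{ij}(u,x)$, normalized to equal $1$ at $u=\infty$. This is the ratio in the relation between $e_j$ and the normalized series $\psi_i^+$. So (B2) follows as before, and (B3) is a defining relation.

Finally, $C$ is spanned over $\Gamma$ by a group of monomials in the $\prod_rw_{i,r}$, with half-integral or formal exponents. It has the required basis as in §7.2. Theorem 2.5 now proves Theorem C. ∎
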